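\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\adt}{\tilde{A}_2}
\newcommand{\chinf}{\operatorname{ch}(X^\infty)}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\title{Dimension and absolute continuity of stationary measures on $\adt$-buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a finitely supported symmetric random walk on a group acting on a locally finite, possibly exotic, $\adt$-building. The action is assumed non-elementary and minimal at infinity, which holds for every cocompact lattice. Let $\delta$ be the ratio of the entropy to the Lyapunov exponent. We prove that the stationary measure on the projective plane at infinity has dimension $\min\{\delta,(1+\delta)/2,2\}$, and that it is absolutely continuous if $\delta>3$. Its projection to every panel tree has dimension $\min\{\delta,1\}$, and is absolutely continuous if $\delta>1$. The proofs use no coordinates. They rest on a version of Marstrand's theorem in which the center of projection is drawn from a doubling measure of arbitrarily small dimension.
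\end{abstract}
\maketitle

\section{Introduction}

\subsection{Stationary measures and buildings}
Le Bars \cite{LB} extended the qualitative part of Furstenberg's theory to buildings of type $\adt$: a non-elementary symmetric random walk has a unique stationary measure on the chambers at infinity, and a simple Lyapunov spectrum. The next questions are the dimension of the stationary measures, and their absolute continuity.

For real matrices, these questions were studied by Kaimanovich and Le Prince \cite{KL}. Exact dimensionality is due to Rapaport \cite{Ra} and to Ledrappier and Lessa \cite{LL}. Under separation assumptions, the dimension was computed by Hochman and Solomyak \cite{HSo} for $\SL_2(\mathbb R)$, and by Li, Pan and Xu \cite{LPX} for $\SL_3(\mathbb R)$ in terms of the Furstenberg entropy, following B\'ar\'any, Hochman and Rapaport \cite{BHR}. Absolute continuity above the entropy threshold was recently obtained for $\SL_2(\mathbb R)$, under exponential separation, in \cite{AC}. In the other direction, finitely supported walks on Fuchsian groups and on many hyperbolic lattices have singular stationary measures \cite{KT,Be,Bo}.

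The dimension formulas above rely on Hochman's inverse theorem for convolutions on the real line. Over $\mathbb F_q((t))$ this tool is obstructed by additive subgroups. For an exotic building there is no field at all, and a cocompact lattice has no infinite linear quotient \cite{BCL}. In this paper we answer both questions, for the measures on the vertices at infinity, using only incidence geometry.

\subsection{Statements of the results for abstract buildings}
Let $X$ be a thick locally finite building of type $\adt$ and of order $q$, and let $o$ be a vertex. Logarithms are taken in base $q$. The vertices at infinity form a projective plane, with set of \emph{points} $X_1^\infty$ and set of \emph{lines} $X_2^\infty$. The \emph{ball} $B_n(p)$ \emph{of level $n$} consists of the points whose ray from $o$ shares its first $n$ edges with the ray $[o,p)$. The \emph{visual measure} gives the same mass to all balls of the same level. We say that a measure $\lambda$ has \emph{dimension} $s$ if
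\[
\liminf_{n\to\infty}-\tfrac1n\log\lambda(B_n(p))=s\qquad\text{for $\lambda$-almost every }p,
\]
and \emph{exact dimension} $s$ if moreover the limit exists. The visual measure has dimension $2$.

We make the following standing assumptions.
\begin{itemize}
\item $G$ is a countable group acting on $X$ by type-preserving automorphisms. The action is non-elementary (no bounded orbit in $X$, no finite orbit at infinity), and is minimal on $X_1^\infty$ and on $X_2^\infty$.
\item $\mu$ is a symmetric probability measure on $G$ with finite generating support.
\end{itemize}
Let $(Z_n)$ be the random walk and $\nu$ the stationary measure on $\chinf$. We denote by $\nu_1$ the image of $\nu$ in $X_1^\infty$; all statements hold dually for $X_2^\infty$. The Lyapunov vector is $(\chi,\chi)$ in the basis of fundamental coweights, with $\chi>0$. We put
\[
h=\lim_n\tfrac1nH(Z_no),\qquad \delta=h/\chi,
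\]
where $H$ is the Shannon entropy. The limit exists by Lemma \ref{entropy}. If the action is proper, $h$ is the usual asymptotic entropy of $\mu$.

\begin{thmi}[Dimension]\label{A}
The measure $\nu_1$ has dimension
\[
\min\Big\{\delta,\ \frac{1+\delta}2,\ 2\Big\}.
\]
If the action is proper, this dimension is exact.
\end{thmi}

The walk contracts the plane at the two rates $\chi$ and $2\chi$, so this number is the Lyapunov dimension. A change of behavior occurs when it reaches $2$.

\begin{thmi}[Absolute continuity]\label{B}
If $\delta>3$, then $\nu_1$ is absolutely continuous with respect to the visual measure. If $\delta<3$, then the projection $(\chinf,\nu)\to(X_1^\infty,\nu_1)$ is a measurable isomorphism.
\end{thmi}

For a proper action, $(\chinf,\nu)$ is the Poisson--Furstenberg boundary \cite[Corollary 6.2]{KM}. So when $\delta<3$, the points at infinity alone form this boundary.

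The lines through a point $u$ are the ends of the panel tree $T_u$, which has its own balls and visual measure. For a measure $\lambda$ on $X_1^\infty$, let $\lambda^u$ be its image under the \emph{radial projection} $p\mapsto up$. In the spirit of \cite{HSh}, we show that $\nu_1$ has no exceptional projection.

\begin{thmi}[Panel trees]\label{C}
For every $u\in X_1^\infty$, the measure $\nu_1^u$ has dimension $\min\{\delta,1\}$. This dimension is exact if the action is proper. If $\delta>1$, then $\nu_1^u$ is absolutely continuous.
\end{thmi}

Our main tool involves no group. We say that a probability measure $\tau$ on $X_1^\infty$ is \emph{radially doubling} if there is $\kappa>0$ such that, for every point $p$, each ball of level $n+1$ in $\partial T_p$ has $\tau^p$-measure at least $\kappa$ times that of the ball of level $n$ containing it.

\begin{thmi}[Radial projections]\label{D}
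Let $\tau$ be radially doubling, and let $\lambda$ be a probability measure of dimension $s$ on $X_1^\infty$. For $\tau$-almost every $u$, the measure $\lambda^u$ has dimension $\min\{s,1\}$, and it is absolutely continuous if $s>1$.
\end{thmi}

In the classical projection theorems of Marstrand and Kaufman \cite{Ma,Ka}, the set of directions must have large enough dimension. Here $\tau$ may have arbitrarily small dimension, and no regularity is required of $\lambda$.

\subsection{Results for lattices and algebraic groups}
The standing assumptions hold for cocompact lattices (Lemma \ref{minimal}). They also hold for finitely generated dense subgroups of $\SL_3(K)$, where $K$ is a non-Archimedean local field of any characteristic. In that case $\nu_1$ is the Furstenberg measure on $\mathbf P^2(K)$.

Derimay \cite{De} constructed random walks on cocompact lattices whose stationary measure is visual. They have an exponential moment in general, and finite support in the vertex-transitive case. For points and lines, we obtain finite support for every lattice, in a stable way.

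\begin{cori}\label{E}
Let $G$ act properly and cocompactly on $X$, preserving types. There exist a finite symmetric generating set $S$ and a non-empty open set of symmetric probability measures on $S$ whose stationary measures on $X_1^\infty$ and $X_2^\infty$ are absolutely continuous.
\end{cori}

We do not decide absolute continuity at the critical values $\delta=1$ and $\delta=3$, nor that of $\nu$ itself. Minimality cannot simply be dropped, see Remark \ref{sub}.

\subsection{Structure of the proof}
To prove Theorem \ref{D}, we cut a thin cone into shorter and shorter pieces. Moving the apex shuffles these pieces against each other, which damps the irregularities of their sum. Comparing nearby directions inside a tube is a familiar device for regular sets, see \cite{BHR,Or,Wu}. We need a weighted form of it that can be iterated over all scales (Lemma \ref{iteration}).

The measure $\nu_1$ is radially doubling, so we may take $\tau=\lambda=\nu_1$. At a small scale, $\nu_1$ is then an average of measures carried by lines, each of which is a projection of $\nu_1$. We count the intersections of these lines according to their angle, as in C\'ordoba's argument for the Kakeya problem \cite{Co}. This gives a self-improving inequality for the dimension. Absolute continuity comes from the orthogonality of transverse lines.

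\subsection{Structure of the article}
Section \ref{s2} sets up the geometry at infinity, and Section \ref{s3} proves Theorem \ref{D}. Section \ref{s4} contains the estimates on the random walk. We decompose $\nu_1$ along lines in Section \ref{s5}, and prove the remaining statements in Section \ref{s6}.

\section{Affine buildings of type $\adt$}\label{s2}

Edges of $X$ have length $1$. A chamber at infinity is a pair $(p,\ell)$ with $p\in\ell$, and $pp'$ is the line through $p$ and $p'$. Each statement below has a dual, which we use freely.

\subsection{Busemann cocycles and panel trees}
For a vertex at infinity $u$, represented by a ray $c$, put
\[
\beta_u(x,y)=\tfrac23\lim_{t\to\infty}\big(d(y,c(t))-d(x,c(t))\big).
\]
Let $\theta(x,y)=(m_1,m_2)$ be the type of a pair of vertices, the first coordinate being in the direction of the points. Along an edge of type $(1,0)$, we have $\beta_p\in\{-\frac23,\frac13\}$ for a point and $\beta_\ell\in\{-\frac13,\frac23\}$ for a line. Hence
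\[
\|x,y\|:=\max_u|\beta_u(x,y)|=\tfrac13\max\{2m_1+m_2,\ m_1+2m_2\},
\]
and $-(\beta_p+\beta_\ell)(x,y)\le|x,y|:=m_1+m_2\le2\|x,y\|$. The first of these two inequalities is an equality if $y$ lies in the sector $Q(x,(p,\ell))$.

The number of vertices $y$ with $\theta(x,y)=(m_1,m_2)$ lies between $q^{2(m_1+m_2)}$ and $3q^{2(m_1+m_2)}$. For every chamber $(p,\ell)$, the Poisson kernel $q^{-2(\beta_p+\beta_\ell)}$ has the mean value property on these spheres \cite{CM,Pa}. Therefore
\begin{equation}\label{poisson}
\sum_{y:\ \theta(x,y)=(m_1,m_2)}q^{-2|x,y|-2(\beta_p+\beta_\ell)(x,y)}\le3 .
\end{equation}

The panel tree $T_\ell$ is $(q+1)$-regular, and its ends are the points of $\ell$. The projection $\pi_\ell:X\to T_\ell$ maps a ray $[x,p)$, $p\in\ell$, edge by edge onto the ray from $\pi_\ell(x)$ to $p$. The Busemann cocycle of the end $p$ is $2\beta_p-\beta_\ell$, as one checks in the apartments containing $(p,\ell)$.

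\subsection{Valuations}
For two points, or two lines, let $v_x(\cdot,\cdot)\in\mathbb N\cup\{\infty\}$ be the number of edges shared by the corresponding rays from $x$. Then $q^{-v_x}$ is an ultrametric. We write $v=v_o$. There are $q^2+q+1$ balls of points of level $1$, and a ball of level $n\ge1$ contains $q^2$ balls of level $n+1$.

The number $v_x(p,p')$ is the Gromov product of $p$ and $p'$ in $T_{pp'}$, based at $\pi_{pp'}(x)$. Indeed, with $\ell=pp'$, the sectors $Q(x,(p,\ell))$ and $Q(x,(p',\ell))$ meet in a half-strip along $[x,\ell)$, and both numbers are the width of this strip. The identity in (b) below is Van Maldeghem's sine rule \cite{VM}.

\begin{lem}\label{val}
Let $x,y$ be vertices and write $\beta_u=\beta_u(x,y)$. Let $p\ne p'$ be points and let $\ell$ be a line.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $v_y(p,p')=v_x(p,p')+\beta_p+\beta_{p'}-\beta_{pp'}$.
\item The number $v_x(p,\ell):=v_x(p,z)+v_x(pz,\ell)$ does not depend on the choice of $z\in\ell\setminus\{p\}$. It equals $\max_{z\in\ell}v_x(p,z)$, and $v_y(p,\ell)=v_x(p,\ell)+\beta_p+\beta_\ell$.
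\item The distance from $\pi_\ell(x)$ to $\pi_\ell(y)$ is at most $2\|x,y\|-|\beta_\ell|$.
\item $\beta_p\le\max\big\{\beta_{p'},\ \|x,y\|+\min(0,\beta_{pp'})-v_x(p,p')\big\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is the change of base point for Gromov products in a tree.

For (b) we may assume $p\notin\ell$. By (a) and its dual, each expression $v_x(p,z)+v_x(pz,\ell)$ increases by $\beta_p+\beta_\ell$ when $x$ is replaced by $y$. The expressions given by $z$ and $z'$ both vanish at a vertex of the apartment whose boundary is the triangle $p,z,z'$, so they agree everywhere. Some line through $p$ has valuation $0$ with $\ell$, which gives the formula with the maximum.

The distance $\rho$ in (c) equals $\max_{z\in\ell}(2\beta_z-\beta_\ell)$, and also $\max_{z\in\ell}(\beta_\ell-2\beta_z)$. This proves (c).

For (d), take $\ell=pp'$. If $\beta_p>\beta_{p'}$, the segment $[\pi_\ell(x),\pi_\ell(y)]$ follows the ray to $p'$ for longer than the ray to $p$. Hence $2\beta_p-\beta_\ell=\rho-2v_x(p,p')$, and we apply (c).
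\end{proof}

For distinct points $u,p,p'$, computing $v(p',up)$ in two ways gives
\begin{equation}\label{sine}
v(p,p')+v(pp',pu)=v(p',up)=v(u,p')+v(up,up').
\end{equation}
In particular $v(up,up')\ge v(p,p')-v(u,p')$. If $v(u,\ell)=0$, then $p\mapsto up$ is an isometry from $\ell$ onto $\partial T_u$.

\subsection{Shadows}
We say that a vertex at infinity $u$ is in the \emph{$(k,\eta)$-shadow} of $y$ seen from $x$ if $\|x,y\|\le k+\eta$ and $\beta_u(x,y)\le-k+\eta$. By default $x=o$. Since $v_y\ge0$, Lemma \ref{val} shows that points $p,p'$ and a line $\ell$ in this shadow satisfy
\begin{equation}\label{shadow}
v_x(p,p')\ge k-3\eta,\qquad v_x(p,\ell)\ge2k-2\eta .
\end{equation}
For $\xi\in\chinf$, let $c_\xi(b)$ be the vertex of type $(b,b)$ in $Q(o,\xi)$.

\begin{lem}\label{sector}
Let $\xi=(p,\ell)$ and $\xi'=(p',\ell')$ be chambers.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $p$ and $\ell$ are in the $(b,\eta)$-shadow of $y$, then $d(y,c_\xi(b))^2\le12b\eta+3\eta^2$.
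\item If $v(p,p')\ge2b$ and $v(\ell,\ell')\ge b$, then $c_\xi(b)=c_{\xi'}(b)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $c$ be the ray from $o$ to the midpoint of $\xi$, so that $c_\xi(b)=c(\sqrt3\,b)$. Its Busemann function is $\frac{\sqrt3}2(\beta_p+\beta_\ell)(o,\cdot)$. By the CAT(0) inequality, $t\mapsto d(y,c(t))^2-t^2$ is convex, with asymptotic slope $\sqrt3(\beta_p+\beta_\ell)(o,y)$. Since $d(o,y)^2\le3\|o,y\|^2$, we get
\[
d(y,c_\xi(b))^2\le3b^2+3(b+\eta)^2-6b(b-\eta).
\]

(b) Let $y=c_{\xi'}(b)$ and $\beta_u=\beta_u(o,y)$. Then $\|o,y\|=b$ and $\beta_{p'}=\beta_{\ell'}=-b$. Lemma \ref{val}(d) gives $\beta_p\le-b$. As $v(p,\ell')\ge2b$, there is a line $\ell''\ni p$ with $v(\ell',\ell'')\ge2b$, so $\beta_{\ell''}\le-b$. The lines $\ell$ and $\ell''$ pass through $p$ and satisfy $v(\ell,\ell'')\ge b$, so the dual of Lemma \ref{val}(d) gives $\beta_\ell\le-b$. We conclude by (a) with $\eta=0$.
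\end{proof}

\begin{lem}\label{minimal}
A proper cocompact type-preserving action on $X$ is non-elementary, and minimal on $X_1^\infty$ and $X_2^\infty$.
\end{lem}

\begin{proof}
A discrete cocompact group fixes no point at infinity, because $X$ has no Euclidean factor \cite[Corollary 2.7]{AB}. Applied to subgroups of finite index, this gives the first claim.

Suppose that a non-empty closed invariant set $F\subseteq X_1^\infty$ misses a ball $B_j(p)$. Let $y_k=c_\xi(k)$ for a chamber $\xi$ containing $p$. Lemma \ref{val}(a) gives $\beta_u(o,y_k)>-j$ for all $u\in F$. Choose a line $\ell_k$ with $\beta_{\ell_k}(o,y_k)=k$. Then $v_{y_k}(u,\ell_k)\ge k-j$ for all $u\in F$. Translating $y_k$ near $o$ and passing to a limit of lines, we find that $F$ lies in a line. So there is a fixed point or a fixed line, a contradiction.
\end{proof}

\section{Radial projections}\label{s3}

A \emph{cone of level $n$ with apex $u$} is a set
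\[
C_n(u,\ell)=\{p\ne u: v(up,\ell)\ge n\},\qquad \ell\ni u .
\]
If $n\ge1$, it is the union of $q$ cones of level $n+1$, its \emph{children}. Throughout this section, $\tau$ is radially doubling with constant $\kappa$. By \eqref{sine}, a ball $B$ of level $i$ lies in a cone of level $i$ whose apex has valuation $0$ with $B$. Each child has a sibling, so
\begin{equation}\label{small}
\tau(B)\le(1-\kappa)^i .
\end{equation}

Let $\lambda$ be a measure of mass at most $1$ on $X_1^\infty$. For a cone $T$, put $\Delta(T)=\sum_{T'}|\lambda(T')-\lambda(T)/q|$, the sum running over the children of $T$. Let $\Delta_n(u)$ be the sum of $\Delta(T)$ over all cones of level $n$ with apex $u$. This is the $L^1$-distance between the densities of $\lambda^u$ at levels $n$ and $n+1$. We will prove the following quantitative form of Theorem \ref{D}.

\begin{prop}\label{proj}
Let $0<s\le2$ and $0<t<\min(s,1)$. There are $C,c>0$ with the following property. Let $n_0\ge1$, and assume that $\lambda(B)\le q^{-sn}$ for every ball $B$ of every level $n\ge n_0$.
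\begin{enumerate}[label=\textup{(\alph*)}]
\item For all $(u,p)$ outside a set of $\tau\otimes\lambda$-measure at most $Cq^{-cn_0}$, we have $\lambda(C_n(u,up))\le q^{-t(n-n_0)}$ for all $n\ge0$.
\item If $s>1$, then $\int\sum_{n\ge n_0}\Delta_n(u)\,d\tau(u)\le Cq^{-cn_0}$.
\end{enumerate}
\end{prop}

\subsection{Iteration along a cone}

\begin{lem}\label{numeric}
Let $0<\gamma<1$. If $\alpha>0$ is small enough, then for any family of at most $q^2$ numbers $P_e>0$ with $\sum P_e\le1$, and any $z_e\ge0$,
\[
\gamma\sum z_e^2+(1-\gamma)\Big(\sum z_e\Big)^2\le(1+q^2\alpha^2)\sum P_e^{\alpha-1}z_e^2 .
\]
\end{lem}

\begin{proof}
Put $\phi(P)=(1-\gamma)/(P^{\alpha-1}-\gamma)$. The inequality $\phi(P)\le P$ is equivalent to $1-\gamma+\gamma P\le P^\alpha$. This holds at $P=1$, and at $P=\alpha^4$ if $\alpha$ is small, hence on $[\alpha^4,1]$ by concavity. For $P<\alpha^4$ and $\alpha\le\frac12$, we have $\phi(P)\le P^{1-\alpha}\le\alpha^2$. Thus $\sum\phi(P_e)\le1+q^2\alpha^2$.

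The numbers $w_e=(1+q^2\alpha^2)P_e^{\alpha-1}-\gamma$ therefore satisfy $(1-\gamma)\sum w_e^{-1}\le1$. By Cauchy--Schwarz, $(1-\gamma)(\sum z_e)^2\le\sum w_ez_e^2$.
\end{proof}

Fix $n\ge1$. Let $B$ be a ball of level $i\in[1,n]$ and let $u\notin B$. The number $r=v(u,p)<i$ does not depend on $p\in B$. For $p\in B$, put
\[
A(p,u)=\{p'\in B:v(p',up)\ge n\}=B\cap C_{n-r}(u,up),
\]
where the second equality is \eqref{sine}. We call these sets the \emph{$(i,u)$-cells}. To such a cell $A$ we attach the vector
\[
x(A,u)=\big(\lambda(A\cap T')-\lambda(A)/q\big)_{T'}\in\mathbb R^q,
\]
indexed by the children $T'$ of the cone. Its Euclidean norm is at most $\lambda(A)$. Omitting null cells, we define
\[
S_i^n=\int\sum_{A\ (i,u)\text{-cell}}\lambda(A)^{\alpha-1}\|x(A,u)\|^2\,d\tau(u).
\]

\begin{lem}\label{iteration}
If $\alpha$ is small enough in terms of $\kappa$, then for $1\le i<n$,
\[
S_i^n\le(1+q^2\alpha^2)S_{i+1}^n+4\kappa^{-1}(1-\kappa)^i .
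\]
\end{lem}

\begin{proof}
Put $j=n-i$ and fix a ball $B$ of level $i$.

\emph{Rectangles.} For $p\in B$ and $u\notin B$, let $W(p,u)=C_j(p,pu)\setminus B$. By \eqref{sine}, a point $p'\in B\setminus\{p\}$ lies in $A(p,u)$ if and only if $v(pp',pu)\ge n-v(p,p')$. The right-hand side is at most $j$, so $A(p,u')=A(p,u)$ for every $u'\in W(p,u)$.

Let $p'\in A(p,u)$ and $u'\in W(p,u)$. Then $v(pu,p'u)>j$ and $v(pu',p'u')>j$, so $v(p'u,p'u')\ge j$ by the ultrametric inequality. By symmetry, $W(p',u)=W(p,u)$. Hence the rectangles $A(p,u)\times W(p,u)$ partition $B\times B^c$. Fix one of them, $A\times W$, of positive measure. We write $\E$ for the $\tau$-average over $u\in W$.

\emph{Atoms.} The balls of level $i+1$ cut $A$ into at most $q^2$ non-empty pieces $A_e$, which are $(i+1,u)$-cells for every $u\in W$. Two distinct points $p,p'\in A$ lie in the same child if and only if
\begin{equation}\label{child}
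v(pp',pu)\ge n+1-v(p,p').
\end{equation}
If they belong to the same piece, the right-hand side is at most $j$. So the children cut $A_e$ into \emph{atoms} that do not depend on $u\in W$.

There are exactly $q$ atoms in $A_e$. Indeed, take $p\in A_e$ and a line $\ell\ni p$ with $v(\ell,pu)=0$. The set $\ell\cap B_n(p)$ lies in $A_e$, and by \eqref{child} its $q$ sub-balls of level $n+1$ lie in distinct children.

Thus $x(A_e,u)$ is a permutation of a fixed vector $x_e$ of zero sum, indexed by the atoms of $A_e$. Moreover $x(A,u)=\sum_ex(A_e,u)$. For $e\ne e'$,
\[
\E\,\langle x(A_e,u),x(A_{e'},u)\rangle=\langle x_e,Kx_{e'}\rangle,
\]
where $K(a,a')$ is the probability that the atoms $a\subseteq A_e$ and $a'\subseteq A_{e'}$ lie in the same child. The matrix $K$ is doubly stochastic.

\emph{Contraction.} Call $p\in A$ \emph{good} if the cone $T=C_j(p,pu)$, which does not depend on $u\in W$, satisfies $\tau(T\cap B)\le\frac\kappa2\tau(T)$. Suppose that an atom $a\subseteq A_e$ contains a good point $p$, and let $p'\in a'$. Then $v(p,p')=i$, and \eqref{child} says that $u$ lies in the child $C_{j+1}(p,pp')$ of $T$. By the doubling property, $K(a,a')\ge\kappa/2$ for every $a'$.

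Now $\|x_{e'}\|^2-\|Kx_{e'}\|^2$ is the sum of the variances of $x_{e'}$ with respect to the rows of $K$. Since $x_{e'}$ has zero sum, the row $a$ alone contributes at least $\frac\kappa2\|x_{e'}\|^2$. Therefore
\[
\langle x_e,Kx_{e'}\rangle\le(1-\gamma)\|x_e\|\,\|x_{e'}\|,\qquad\gamma=\kappa/4 .
\]
Apply Lemma \ref{numeric} to the non-null pieces containing a good point, with $P_e=\lambda(A_e)/\lambda(A)$ and $z_e=\|x_e\|$. Let $A'$ be the union of the pieces with no good point. Adding them increases $\|x(A,u)\|^2$ by at most $2\lambda(A)\lambda(A')$. We obtain
\[
\lambda(A)^{\alpha-1}\,\E\|x(A,u)\|^2\le(1+q^2\alpha^2)\sum_e\lambda(A_e)^{\alpha-1}\|x_e\|^2+2\lambda(A').
\]

Multiply by $\tau(W)$ and sum over all rectangles and all $B$. For a given $p\in B$, the cones $T$ of level $j$ and apex $p$ that violate the condition above have total measure at most $2\tau(B)/\kappa$. With \eqref{small}, this bounds the error term.
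\end{proof}

\subsection{Proof of the projection theorem}

\begin{lem}\label{heavy}
Let $0<t<s\le2$. There are $C,c>0$ such that, if $\lambda(B)\le q^{-sn}$ for all balls of level $n\ge N\ge1$, then
\[
\int\sum_T\Delta(T)\,d\tau(u)\le Cq^{-cN},
\]
where $T$ runs over the cones of level $N$ and apex $u$ with $\lambda(T)\ge q^{-tN}$.
\end{lem}

\begin{proof}
Put $\zeta=(s-t)/8$ and $i=\lceil\zeta N\rceil$. An $(n,u)$-cell for the parameter $n$ is a ball of level $n$, so $S_n^n\le q^{-\alpha sn}$ for $n\ge N$. Choose $\alpha$ so small that Lemma \ref{iteration} applies, $(1+q^2\alpha^2)^2\le q^{\alpha\zeta}$ and $(1-\kappa)^\zeta\le q^{-\alpha s}$. Iterating the lemma, we get
\[
S_i^n\le Cq^{-\alpha(s-\zeta)N}\qquad(N\le n\le2N).
\]

Cut each cone $T$ by the balls of level $i$, and bound $\Delta(T)$ by the triangle inequality. The ball containing $u$ contributes at most $2\lambda(B_i(u))$ in total. By \eqref{small}, this has average at most $2(1-\kappa)^i$. Every other piece $A$ is an $(i,u)$-cell for a parameter $n=N+r\le2N$, and contributes at most $\sqrt q\,\|x(A,u)\|$.

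There are at most $2q^{2i}$ pieces in $T$. So those with $\lambda(A)<q^{-(s-4\zeta)N}$ have total mass at most $Cq^{-2\zeta N}\lambda(T)$. For the remaining pieces, Cauchy--Schwarz gives
\[
\Big(\int\sum_A\|x(A,u)\|\,d\tau\Big)^2\le\int\sum_A\frac{\|x(A,u)\|^2}{\lambda(A)}\,d\tau\le q^{\alpha(s-4\zeta)N}\sum_{n=N}^{2N}S_i^n .
\]
The last expression is at most $CNq^{-3\alpha\zeta N}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proj}]
(a) Call a cone $T$ of level $n\ge n_0$ \emph{bad} if $\lambda(T)\ge q^{-tn}$ and $\Delta(T)>(q^{-t}-q^{-1})\lambda(T)$. By Lemma \ref{heavy}, the pairs $(u,p)$ such that $p$ lies in a bad cone with apex $u$ have measure at most $Cq^{-cn_0}$. For the other pairs, the numbers $a_n=\lambda(C_n(u,up))$ satisfy $a_{n+1}\le\max(q^{-tn},q^{-t}a_n)$ for $n\ge n_0$. The claim follows by induction.

(b) Apply Lemma \ref{heavy} with an exponent $t'\in(1,s)$. The cones of level $n$ with $\lambda(T)<q^{-t'n}$ have total mass at most $2q^{(1-t')n}$.
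\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $0<s'<s$. Restrict $\lambda$ to the set of $p$ such that $\lambda(B_n(p))\le q^{-s'n}$ for all $n\ge j$. The resulting measures $\lambda_j$ increase to $\lambda$, and $\lambda_j$ satisfies the hypothesis of Proposition \ref{proj} for every $n_0\ge j$.

Letting $n_0\to\infty$ in (a), we see that for almost every $u$ the lower local dimension of $\lambda_j^u$ is at least $\min(s',1)$ almost everywhere. By martingale convergence, $\lambda_j^u$ and $\lambda^u$ have the same local dimensions $\lambda_j^u$-almost everywhere. This gives the lower bound. The upper bound holds because $\partial T_u$ has dimension $1$ and radial projections are locally Lipschitz, by \eqref{sine}.

If $s'>1$, then (b) shows that the densities of $\lambda_j^u$ at successive levels converge in $L^1$. So $\lambda_j^u$ is absolutely continuous for every $j$, and so is $\lambda^u$.
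\end{proof}

\section{Estimates on the random walk}\label{s4}

From now on the standing assumptions hold. We use the following results of \cite{LB}. The stationary measure $\nu$ on $\chinf$ is unique. It is the law of a random chamber $\xi=(p,\ell)$, and $Z_n^{-1}\xi$ has law $\nu$ and is independent of the first $n$ steps. The sequence $(Z_no)$ sublinearly tracks a ray towards the interior of $\xi$, whose type is invariant under the opposition involution. Hence, almost surely,
\begin{equation}\label{lln}
\tfrac1n\|o,Z_no\|\to\chi,\qquad\tfrac1n\beta_p(o,Z_no)\to-\chi,\qquad\tfrac1n\beta_\ell(o,Z_no)\to-\chi .
\end{equation}

\subsection{Large deviations}
The first lemma follows the usual argument for cocycles with a unique average, see \cite{BQ}.

\begin{lem}\label{ld}
Let $\eps>0$. Outside an event of probability exponentially small in $n$, both $p$ and $\ell$ are in the $(\chi n,\eps n)$-shadow of $Z_no$.
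\end{lem}

\begin{proof}
For large $L$ we have $\E\|o,Z_Lo\|\le(\chi+\eps/2)L$. The bound on $\|o,Z_no\|$ follows from subadditivity and Hoeffding's inequality for blocks of length $L$.

Put $p^+=Z_n^{-1}p$. Then $-\beta_p(o,Z_no)=\beta_{p^+}(o,Z_n^{-1}o)$, and $Z_n^{-1}$ has the law of $Z_n$ and is independent of $p^+$. By \eqref{lln}, the cocycle identity and stationarity, the continuous function $\varphi(u)=\E\,\beta_u(o,Z_1o)$ therefore has $\nu_1$-integral $\chi$.

Since $\nu$ is the only stationary measure on the compact space $\chinf$, the Ces\`aro averages of $\varphi$ along the walk converge uniformly to $\chi$. So for large $L$ we have $\E\,\beta_u(o,Z_Lo)\ge(\chi-\eps/2)L$ for all $u$. Azuma's inequality shows that $\beta_u(o,Z_no)\ge(\chi-\eps)n$ outside an exponentially small event, uniformly in $u$. This proves the claim for $p$, and dually for $\ell$.
\end{proof}

Let $P_n$ be the law of $Z_no$, and define for the moment $h=\limsup H(Z_no)/n$.

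\begin{lem}\label{entropy}
Let $\eps>0$. Outside an event of exponentially small probability, $P_n(Z_no)\le q^{-(h-\eps)n}$. Consequently $H(Z_no)/n\to h$, and $-\frac1n\log P_n(Z_no)\to h$ in probability.
\end{lem}

\begin{proof}
Let $R$ bound $|o,go|$ on the support of $\mu$. Choose $L$ such that
\[
H(Z_Lo)\ge(h-\eps)L,\qquad\E|o,Z_Lo|\le(2\chi+\eps)L,\qquad3(RL+1)^2\le q^{\eps L}.
\]
Put $J=\lfloor n/L\rfloor$ and $x_j=Z_{jL}o$. Let $\Pi$ be the probability of the observed sequence $(x_1,\dots,x_J)$. Given the previous terms, the law of $x_j$ is a mixture of translates of $P_L$. By convexity, for small $\alpha>0$,
\[
\E\,\Pi^\alpha\le\Big(\sum_yP_L(y)^{1+\alpha}\Big)^J\le q^{-\alpha(h-2\eps)LJ}.
\]
By Markov's inequality, Hoeffding's inequality and Lemma \ref{ld}, the event $E$ defined by
\[
\Pi\le q^{-(h-3\eps)LJ},\qquad\sum_j|x_{j-1},x_j|\le(2\chi+2\eps)LJ,\qquad|o,x_J|\ge(2\chi-2\eps)LJ
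\]
has an exponentially small complement.

Fix a vertex $y$ and a sector based at $o$ containing $y$. Give each step $(x_{j-1},x_j)$ the weight appearing in \eqref{poisson}, for the chamber of this sector. The total weight of all sequences is at most $q^{\eps LJ}$. A sequence that satisfies $E$ and ends at $y$ has weight at least $q^{-8\eps LJ}$. So there are at most $q^{9\eps LJ}$ such sequences.

Since $Z_no$ is at bounded distance from $x_J$, we get $\Pp(E,\ Z_no=y)\le Cq^{-(h-12\eps)n}$ for every $y$. At most $q^{(h-13\eps)n}$ vertices have $P_n(y)>q^{-(h-13\eps)n}$, and the first claim follows. The others follow because $-\frac1n\log P_n(Z_no)$ is non-negative, with mean at most $h+o(1)$.
\end{proof}

\subsection{The doubling property}

\begin{lem}\label{doubling}
The measure $\nu_1$ is radially doubling.
\end{lem}

\begin{proof}
Fix a point $u$. The path $\pi_u(Z_no)$ in $T_u$ has jumps bounded by an integer $R$ independent of $u$. By minimality, $\nu_1$ has full support. Let $\kappa>0$ be the least mass of a ball of level $R+1$.

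Let $T$ be a cone with apex $u$, corresponding to a vertex $z$ of $T_u$, and let $T'$ be a child of $T$. Suppose that the limit point $p$ lies in $T$. By Lemma \ref{val}(a) and \eqref{lln},
\[
(2\beta_{up}-\beta_u)(o,Z_no)\le2v(u,p)+(\beta_u+2\beta_p)(o,Z_no)\longrightarrow-\infty .
\]
The left-hand side is the Busemann function of the end $up$ along the projected path. So this path comes within distance $R$ of $z$.

Stop the walk the first time this happens, at $g\in G$. Seen from $go$, the set $T'$ contains a cone of level $R+1$, hence a ball of level $R+1$ by \eqref{sine}. So $g\nu_1(T')\ge\kappa$. The strong Markov property gives $\nu_1(T')\ge\kappa\,\nu_1(T)$.
\end{proof}

\subsection{Covering the limit point}
We rescale time by putting $n_k=\lfloor k/\chi\rfloor$, $g_k=Z_{n_k}$ and $y_k=g_ko$. Let $D^*=\min\{\delta,(1+\delta)/2,2\}$.

\begin{lem}\label{cover}
Let $\eps>0$. For large $N$ there is a union $F_N$ of at most $q^{(D^*+\eps)N}$ balls of level $N$ such that $\nu_1(F_N)\to1$. If the action is proper, almost every point lies in $F_N$ for all large $N$.
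\end{lem}

\begin{proof}
Let $\eta=\lceil\eps k\rceil$. With probability tending to $1$, we have $P_{n_k}(y_k)\ge q^{-\delta k-\eta}$, and $p,\ell$ are in the $(k,\eta)$-shadow of $y_k$. For a proper action this holds almost surely for large $k$, by Shannon's theorem \cite{KV}. It leaves at most $q^{\delta k+\eta}$ possible vertices $y_k$.

By \eqref{shadow}, the points of such a shadow lie in one ball of level $k-3\eta$, and have valuation at least $2k-2\eta$ with one fixed line. Hence they lie in at most $q^{k+\eta}$ balls of level $2k-2\eta$. Taking $k=N$ or $k=\lceil N/2\rceil$ gives the exponents $\delta$ and $(1+\delta)/2$, up to $O(\eps)$. The exponent $2$ is trivial.
\end{proof}

By the Borel--Cantelli lemma, applied along a subsequence, the lower local dimension of $\nu_1$ is at most $D^*$ almost everywhere. For a proper action the same holds for the upper local dimension.

\section{Decomposition along lines}\label{s5}

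For a probability measure $\lambda$ on $X_1^\infty$ or on $\partial T_u$, let $D(\lambda)$ be the supremum of the $a>0$ with the following property: for some $c>0$ and all large $n$, every union of at most $q^{an}$ balls of level $n$ has measure at most $q^{-cn}$. We put $D(\lambda)=0$ if there is no such $a$. By the Borel--Cantelli lemma, the lower local dimension of $\lambda$ is at least $D(\lambda)$ almost everywhere. Put $D=D(\nu_1)$. By Lemma \ref{doubling} and \eqref{small}, we have $0<D\le2$.

Fix $0<s<D$, $0<t<\min(s,1)$, a point $u_0$, and $0<\eps<1/100$. For large $N$, put
\[
\eta=\lceil\eps N\rceil,\qquad k=\lceil(N+1)/2\rceil+\eta,\qquad N'=\lfloor3N/4\rfloor,
\]
and
\[
f(b)=\delta b+s(k-b)+t(2k-b).
\]
A quantity is \emph{negligible} if it is $O(q^{-cN})$ for some $c>0$, which may depend on all these choices. The constants in $O(\eta)$ and $O(\sqrt\eps N)$ depend only on the action and on $\mu$.

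\begin{prop}\label{model}
For large $N$ there is a finite family of weights $a_w>0$ with $\sum a_w\le1$, of lines $\ell_w$, and of measures $\lambda_w$ of mass at most $1$ carried by $\ell_w$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item On the partition into the sets $B_{N+1}(p)\times B_\eta(\ell)$, the total variation distance between $\nu$ and $\sum a_w\,\lambda_w\otimes\mathbf 1_{\ell_w}$ is negligible. Here $\mathbf 1_{\ell_w}$ is the Dirac mass at $\ell_w\in X_2^\infty$.
\item We have $v(u_0,\ell_w)<\eta$. The measure $\lambda_w$ is carried by one ball of level $k-9\eta$, and $\lambda_w(B)\le q^{-t(n-k)+4\eta}$ for every ball $B$ of every level $n$.
\item If $s>1$, then on each ball of level $N'$, the measure $\lambda_w$ is a multiple of the visual measure of $\ell_w=\partial T_{\ell_w}$.
\item For $0\le b\le k$, summing over the pairs with $\min\{k,v(\ell_w,\ell_{w'})\}=b$,
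\[
\sum_{w,w'}a_wa_{w'}\sum_{B\text{ of level }N}\lambda_w(B)\lambda_{w'}(B)\le q^{-f(b)+O(\sqrt\eps N)} .
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: good paths.} Let $Y$ be the set of points $z$ such that $\nu_1(B_n(z))\le q^{-sn}$ for all $n\ge\eta$. As $s<D$, its complement is negligible. Let $\Omega_N$ be the event that, for all $0\le b\le b'\le k$:
\begin{enumerate}[label=(E\arabic*)]
\item $\|y_b,y_{b'}\|\le b'-b+\eta$;
\item $p$ and $\ell$ are in the $(k,\eta)$-shadow of $y_k$;
\item $P_{n_b}(y_b)\le q^{-\delta b+\eta}$;
\item $g_b^{-1}p\in Y$;
\item $v(u_0,\ell)<\eta$.
\end{enumerate}
Its complement is negligible. Indeed, (E1) and (E3) are trivial when $b'-b$, respectively $b$, is less than a small multiple of $\eta$. Otherwise they follow from Lemmas \ref{ld} and \ref{entropy}, and (E2) is Lemma \ref{ld}. If (E5) fails, Lemma \ref{val}(b) puts $\ell$ in a fixed ball or a fixed dual cone of level $\lfloor\eta/2\rfloor$. Both are negligible by the dual of Lemma \ref{doubling}.

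The index $w$ will be a sequence of $n_k$ steps, and $a_w$ its probability. We keep only those $w$ with $\Pp(\Omega_N\mid w)\ge\frac12$, which discards a negligible weight. For each of them, let $\ell_w$ be the limit line of some path of $\Omega_N$ extending $w$. Let $I_w$ be the set of points of $\ell_w$ in the $(k,3\eta)$-shadow of $y_k$. By \eqref{shadow}, $I_w$ lies in a ball of level $k-9\eta$. By Lemma \ref{val}(d), it is a union of balls of $\ell_w$ of level $k-\eta$.

\emph{Step 2: the measures.} Apply Proposition \ref{proj} with $\tau=\nu_1$, $\lambda=\nu_1|_Y$ and $n_0=\eta$. By Markov's inequality, there is a set $U$ of points, with negligible complement, such that uniformly for $u\in U$:
\begin{itemize}
\item the set $E(u)$ of $z\in Y$ for which the conclusion of (a) fails is negligible;
\item if $s>1$, then $\sum_{n\ge\eta}\Delta_n(u)$ is negligible.
\end{itemize}
If $u$ has law $\nu_1$ and is independent of $w$, then $g_k^{-1}u$ has law $\nu_1$, because $\mu$ is symmetric. The set $\{u:v(u,\ell_w)=0\}$ contains a ball of level $1$, so its measure is bounded below. After discarding a negligible weight, we can thus choose a point $u_w$ with
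\[
v(u_w,\ell_w)=0,\qquad g_k^{-1}u_w\in U .
\]

Put $\bar p=u_wp\cap\ell_w$. Let $\lambda_w$ be the image under $\bar p$ of the restriction of $\Pp(\cdot\mid w)$ to the event
\[
\Omega_N\cap\{g_k^{-1}p\notin E(g_k^{-1}u_w)\}.
\]
On this event, Lemma \ref{val}(b) and \eqref{shadow} give
\[
v(p,\bar p)=v(p,\ell_w)\ge2k-2\eta\ge N+1,\qquad v(\ell,\ell_w)\ge k-3\eta\ge\eta .
\]
This proves (i). Lemma \ref{val}(d) also shows that $\bar p\in I_w$.

Since $v_{y_k}(u_w,\ell_w)\ge0$, we have $\beta_{u_w}(o,y_k)\ge k-\eta$. By Lemma \ref{val}(c), the images of $o$ and $y_k$ in $T_{u_w}$ are at distance at most $k+3\eta$. A ball of $\ell_w$ of level $n>k+3\eta$ is the trace of a cone of level $n$ with apex $u_w$. Seen from $y_k$, this is a cone of level at least $n-k-3\eta$, with the same children. By the definition of $E(\cdot)$, its $\lambda_w$-measure is at most $q^{-t(n-k-4\eta)}$. For smaller $n$ the bound in (ii) is trivial, so (ii) holds.

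Suppose $s>1$. Let $\lambda_w'\ge\lambda_w$ be the projection of $g_k(\nu_1|_Y)$ from $u_w$ to $\ell_w$. Let $M$ be the operator that replaces a measure on $\ell_w$ by the one that is uniform on each ball of level $N'$, with the same mass on these balls. As $N'-k-3\eta\ge\eta$, the previous paragraph gives
\[
\|\lambda_w'-M\lambda_w'\|\le\sum_{n\ge\eta}\Delta_n(g_k^{-1}u_w)
\]
in total variation. Moreover $\sum a_w\|\lambda_w'-\lambda_w\|$ is negligible, and $M$ is a contraction. So we may replace $\lambda_w$ by $M\lambda_w$. This gives (iii) and preserves (i), (ii) and the fact that $\lambda_w$ is carried by $I_w$.

\emph{Step 3: counting the lines that meet.} Say that $w'$ \emph{meets} $w$ if there are $z\in I_w$ and $z'\in I_{w'}$ with $v(z,z')\ge N$. We claim that for fixed $w$ and $0\le b\le k$,
\begin{equation}\label{count}
\sum\{a_{w'}: w'\text{ meets }w,\ v(\ell_w,\ell_{w'})\ge b\}\le q^{-\delta b-s(k-b)+O(\sqrt\eps N)} .
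\end{equation}
Decreasing $b$ by $O(\eta)$, we may assume that $2b\le N$. We mark with a prime the objects attached to $w'$.

By (E1), $z$ and $\ell_w$ are in the $(b,4\eta)$-shadow of $y_b$. Likewise, $z'$ and $\ell_{w'}$ are in that of $y_b'$. Both parts of Lemma \ref{sector} then give $d(y_b,y_b')=O(\sqrt\eps N)$. So, given $w$, there are $q^{O(\sqrt\eps N)}$ possible vertices $y_b'$. By (E3), each has probability at most $q^{-\delta b+\eta}$.

Fix $z_0\in I_w$, and let $p'$ be the limit point of any path of $\Omega_N$ extending $w'$. By (E1), $z_0$ and $z$ are in the $(k-b,O(\eta))$-shadow of $y_k$ seen from $y_b$. By Lemma \ref{val}(d), $z$ is in the $(k,O(\eta))$-shadow of $y_k'$. So by (E1) again, $z$ and $p'$ are in the $(k-b,O(\eta))$-shadow of $y_k'$ seen from $y_b'$. Apply \eqref{shadow} to both pairs and change the base point with Lemma \ref{val}(a). We find
\[
v_{y_b'}(z_0,p')\ge k-b-O(\sqrt\eps N).
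\]
Thus $(g_b')^{-1}p'$ lies in a ball of this level, determined by $w$ and $g_b'$. By (E4) it also lies in $Y$. Given $g_b'$, this has probability at most $q^{-s(k-b)+O(\sqrt\eps N)}$. Since $\Pp(\Omega_N\mid w')\ge\frac12$, the claim \eqref{count} follows.

\emph{Step 4: proof of \textup{(iv)}.} Only pairs that meet contribute. By (ii), $\lambda_{w'}(B)\le q^{-tk+O(\eta)}$ for each ball $B$ of level $N$. Suppose that $v(\ell_w,\ell_{w'})=b<k$, and let $z_1=\ell_w\cap\ell_{w'}$. For $z\in\ell_w$ we have $v(z,\ell_{w'})=v(z,z_1)+b$. So the balls of level $N$ meeting both lines lie in $B_{N-b}(z_1)$, which has $\lambda_w$-measure at most $q^{-t(k-b)+O(\eta)}$. Hence, also when $b=k$,
\[
\sum_B\lambda_w(B)\lambda_{w'}(B)\le q^{-t(2k-b)+O(\eta)} .
\]
We multiply this by \eqref{count}.
\end{proof}

\section{Dimension and absolute continuity}\label{s6}

We keep the notation of Proposition \ref{model}, and put $\bar\lambda=\sum a_w\lambda_w$.

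\subsection{The dimension formula}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemma \ref{cover}, it suffices to show that $D\ge D^*$. The function $f$ is affine, with $f(0)=(s+2t)k$ and $f(k)=(\delta+t)k$. By (iv),
\[
\sum_{B\text{ of level }N}\bar\lambda(B)^2\le q^{-\min\{s+2t,\ \delta+t\}N/2+O(\sqrt\eps N)} .
\]
By Cauchy--Schwarz and (i), a union of $q^{aN}$ balls of level $N$ is negligible for $\nu_1$ as soon as $2a<\min\{s+2t,\delta+t\}$ and $\eps$ is small enough. Letting $s\to D$ and $t\to\min(D,1)$, we obtain
\[
2D\ge\min\{D,\ \delta-\min(D,1)\}+2\min(D,1).
\]
If $D=2$ there is nothing to prove. Otherwise $0<D<2$, so $2D<D+2\min(D,1)$, and therefore $2D\ge\delta+\min(D,1)$. This reads $D\ge\delta$ if $D\le1$, and $D\ge(1+\delta)/2$ if $D>1$. In all cases $D\ge D^*$.
\end{proof}

In particular $D=D^*$.

\subsection{The two sides of the threshold}

\begin{proof}[Proof of Theorem \ref{B}]
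Assume first $\delta>3$, so that $D=2$. Take $s$ close to $2$ and $t$ close to $1$. For a measure $\lambda$, let $\varphi_n(\lambda)$ be its density at level $n$ with respect to the visual measure, and put $\psi(\lambda)=\varphi_{N+1}(\lambda)-\varphi_N(\lambda)$. There is a constant $c_q$ such that
\begin{align*}
\langle\varphi_n(\lambda_w),\varphi_n(\lambda_{w'})\rangle&=c_q\,q^{2n}(\lambda_w\otimes\lambda_{w'})\{v(z,z')\ge n\}=:J_n,\\
\langle\psi(\lambda_w),\psi(\lambda_{w'})\rangle&=J_{N+1}-J_N .
\end{align*}

Suppose that $b=v(\ell_w,\ell_{w'})\le N-N'$. Let $z_1=\ell_w\cap\ell_{w'}$ and $B=B_{N'}(z_1)$. For $n\in\{N,N+1\}$, a point $z\in\ell_w$ has $v(z,\ell_{w'})\ge n$ if and only if $v(z,z_1)\ge n-b$, and $n-b\ge N'$. By (iii),
\[
J_n=c_q\,q^{2n}\cdot\lambda_w(B)q^{-(n-b-N')}\cdot\lambda_{w'}(B)q^{-(n-N')},
\]
which does not depend on $n$. So $\psi(\lambda_w)$ and $\psi(\lambda_{w'})$ are orthogonal.

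For the other pairs we use $|J_{N+1}-J_N|\le q^2J_N$ and (iv). This gives
\[
\|\psi(\bar\lambda)\|_2^2\le\max_{N/4<b\le k}q^{2N-f(b)+O(\sqrt\eps N)} .
\]
For $s=2$ and $t=1$ we would have $f(b)=4k+(\delta-3)b\ge2N+(\delta-3)N/4$. So for $s,t$ close enough to these values and $\eps$ small, $\|\psi(\bar\lambda)\|_2$ is negligible. By (i), so is $\|\varphi_{N+1}(\nu_1)-\varphi_N(\nu_1)\|_1$. The densities $\varphi_N(\nu_1)$ thus converge in $L^1$, and $\nu_1$ is absolutely continuous.

Assume now $\delta<3$, so that $0<D<2$. Choose $s,t$ such that $s+2t>2D$, and fix $j\ge1$. For a measure $\sigma$ on pairs $(p,\ell)$ and a ball $B$ of points, put
\[
e_B(\sigma)=\sigma(B\times X_2^\infty)-\max_\Lambda\sigma(B\times\Lambda),
\]
where $\Lambda$ runs over the balls of lines of level $j$. We have $e_B(\sigma)^2\le\sum_{\Lambda\ne\Lambda'}\sigma(B\times\Lambda)\sigma(B\times\Lambda')$.

Apply this to $\sigma=\sum a_w\lambda_w\otimes\mathbf 1_{\ell_w}$, and sum over the balls $B$ of level $N$ in the set $F_N$ of Lemma \ref{cover}. By Cauchy--Schwarz and (iv) with $b<j$,
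\[
\Big(\sum_{B\subseteq F_N}e_B(\sigma)\Big)^2\le q^{DN-(s+2t)N/2+O(\sqrt\eps N)},
\]
which is negligible for small $\eps$. By (i) and $\nu_1(F_N)\to1$, we get $\sum_Be_B(\nu)\to0$. So $B_j(\ell)$ agrees with a function of $B_N(p)$ with probability tending to $1$. As $j$ is arbitrary, $\ell$ is almost surely a measurable function of $p$.
\end{proof}

\subsection{Projections to the panel trees}

\begin{proof}[Proof of Theorem \ref{C}]
The upper bounds follow from Theorem \ref{A}, since radial projections are locally Lipschitz and $\partial T_u$ has dimension $1$. For the rest, apply Proposition \ref{model} with $u_0=u$, and put $n=N-\eta$ and $n_1=k-10\eta$. As $N$ varies, $n$ takes all large values.

Let $B_w$ be a ball of level $k-9\eta$ carrying $\lambda_w$. The number $r=v(u,z)\le v(u,\ell_w)<\eta$ does not depend on $z\in B_w$. By \eqref{sine} and Lemma \ref{val}(b), for $z,z'\in B_w\cap\ell_w$,
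\[
v(uz,uz')=v(z,z')+e_w,\qquad e_w=v(u,\ell_w)-2r,\qquad|e_w|<\eta .
\]
So the projection from $u$ is a similarity from $B_w\cap\ell_w$ onto a ball of $\partial T_u$, of level at least $n_1$. Moreover, each ball of level $N+1$ inside $B_w$ projects into a single ball of level $n+1$. By (i), the measures $\nu_1^u$ and $\bar\lambda^u$ are therefore at negligible distance on the balls of level $n+1$.

Suppose $\delta>1$. Then $D>1$, and we take $s>1$. By (iii), each $\lambda_w^u$ is uniform on the balls of level $N'+\eta\le n$. So the densities of $\nu_1^u$ at levels $n$ and $n+1$ are at negligible distance in $L^1$. Hence $\nu_1^u$ is absolutely continuous.

In general, let $D_u=D(\nu_1^u)$ and $0<a<(D_u+t)/2$. Let $F\subseteq\partial T_u$ be a union of at most $q^{an}$ balls of level $n$. Let $F_1$ be the union of the balls of level $n_1$ that contain more than $q^{tN/2-9\eta}$ of them. There are at most $q^{(a-t/2)N+9\eta}$ such balls. For small $\eps$, the set $F_1$ is thus empty or negligible for $\nu_1^u$, because $2a-t<D_u$.

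By (ii), $\lambda_w^u$ is carried by one ball of level $n_1$, and gives mass at most $q^{-tN/2+8\eta}$ to each ball of level $n$. Hence $\lambda_w^u(F\setminus F_1)\le q^{-\eta}$, and $F$ is negligible for $\nu_1^u$. We have shown that $D_u\ge(D_u+t)/2$, that is $D_u\ge t$. Letting $t\to\min(D,1)=\min(\delta,1)$ finishes the proof.
\end{proof}

\subsection{Lattices}

\begin{proof}[Proof of Corollary \ref{E}]
The standing assumptions on the action hold by Lemma \ref{minimal}. Let $S_n=\{g\in G:\|o,go\|\le n\}$. For large $n$, this is a symmetric generating set with at least $cq^{4n}$ elements. Let $\mu$ be any symmetric probability measure on $S_n$ with $0<\mu(g)<2/|S_n|$ for all $g\in S_n$. By subadditivity, $\chi\le n$.

By the spherical function estimates of \cite{CM,Pa}, the adjacency operator of the sphere of type $(m_1,m_2)$ has norm at most $C(1+m_1+m_2)^3q^{m_1+m_2}$ on $\ell^2$ of the vertices. As $|o,go|\le2n$ on $S_n$, convolution by $\mu$ on $\ell^2(G)$ has norm $\|\mu\|\le Cn^5q^{-2n}$. Avez's inequality \cite{Av} gives
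\[
h\ge-2\log\|\mu\|\ge4n-O(\log n).
\]
So $\delta>3$ for large $n$, and Theorem \ref{B} applies.
\end{proof}

\begin{rem}\label{sub}
Let $G$ be a cocompact lattice in $\SL_3(\mathbb F_r((t)))$, and let $\mu$ be as above, so that $\nu_1$ is absolutely continuous. Let $G$ act on the building of $\SL_3(\mathbb F_{r^2}((t)))$, which has order $q=r^2$. This action is proper and non-elementary, but not minimal at infinity. For it we have $\delta>3/2$, while $\nu_1$ is carried by a subplane and has dimension $1<(1+\delta)/2$.
\end{rem}

\end{document}
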